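\documentclass[11pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bH}{\overline{H}}
\newcommand{\tl}[1]{H^{\langle #1\rangle}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}

\title{Odd Torsion in the Stable Homology of the Torelli Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

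\begin{abstract}
By work of Gaifullin and of Kupers and Randal-Williams, the homology of the Torelli group $\I_g^1$ is finitely generated in a stable range and is known rationally. Its torsion has remained undetermined beyond degree one.

We compute $H_n(\I_g^1;\Z_{(p)})$ for every prime $p\ge5$, every $n\le 2p-6$ and $g$ large. It follows that every prime $p\ge 7$ occurs as the order of a stable torsion class. The torsion has two sources. One is the cyclic symmetry of a $p$-fold product of Johnson classes, and the other is arithmetic, involving Bernoulli numbers and the algebraic $K$-theory of $\Z$. We also determine, for all odd $p$, which Miller--Morita--Mumford classes are stably nonzero modulo $p$ on the Torelli group. The odd ones all vanish if and only if $p$ is a regular prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Torelli group}
Write $S_g^1$ for a compact oriented surface of genus $g$ with one boundary component, $\Gamma_g$ for its mapping class group, and $G_g:=\Sp_{2g}(\Z)$. The action on $H_\Z:=H_1(S_g^1;\Z)$ defines the \textit{Torelli group} $\I_g^1$ through the exact sequence
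$$1\to\I_g^1\to\Gamma_g\to G_g\to1 ,$$
and the homology groups of $\I_g^1$ are $G_g$-modules. We are interested in these groups when $g$ is large compared to the degree.

\subsection{The Johnson homomorphism}
The Johnson homomorphism $\I_g^1\to\bigwedge^3H_\Z$ induces maps
$$\psi_n:H_n(\I_g^1;\Z)\to\textstyle\bigwedge^n\big(\bigwedge^3H_\Z\big).$$
For $g\ge3$, Johnson showed that $\psi_1$ is onto and that its kernel is a nonzero finite $2$-group \cite{Joh}. Lindell \cite{Lin} found a large part of the image of $\psi_n\otimes\Q$. He asked whether, for large $g$, the rational homology is finite dimensional, is algebraic, and is detected by $\psi_n$.

All three answers are now known to be positive. After the case $n=2$ was settled by Minahan and Putman \cite{MP}, Gaifullin \cite{Gai} proved that for $n\le g-2$ the group $H_n(\I_g^1;\Z)$ is finitely generated and rationally algebraic. This made unconditional the description of the stable rational cohomology by Kupers and Randal-Williams \cite{KRW}. The kernel of $\psi_n$ is therefore stably equal to the torsion subgroup, and the following questions remain.

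\textbf{Question 1.} At which primes does the stable homology of $\I_g^1$ have torsion?

\textbf{Question 2.} What are the groups $H_n(\I_g^1;\Z)$ for $g\gg0$?

Let $\kappa_i\in H^{2i}(\Gamma_g;\Z)$ be the Miller--Morita--Mumford (MMM) classes. Rationally, the odd ones vanish on the Torelli group and the even ones stably do not \cite{Gai}.

\textbf{Question 3.} What happens to the classes $\kappa_i$ on $\I_g^1$ integrally, or modulo $p$?

Previous work on torsion in degrees $n\ge2$ concerns the prime $2$ and the Birman--Craggs--Johnson homomorphism; see Brendle and Farb \cite{BF} and Vladimirov \cite{Vla}. To our knowledge, no torsion class of odd order has been found before.

\subsection{Traceless tensors and weighted partitions}\label{secNotation}
Our results are stated using the following notation. Unless we say otherwise, $p\ge5$ is a prime and homology has coefficients in $R:=\Z_{(p)}$. We put $H(g):=H_1(S_g^1;R)$ and $\bH(g):=H(g)/p$. The module $H(g)^{\langle m\rangle}\subset H(g)^{\otimes m}$ of \textit{traceless} tensors is the joint kernel of the contractions of two factors by the intersection form.

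A \textit{weighted partition} $P$ of $\{1,\dots,m\}$ is a partition into nonempty parts $S$, each given a weight $w\ge0$ such that the \textit{degree} $2w+|S|-2$ of the part is positive. The sum of these degrees is denoted by $|P|$. We allow $m=0$. Note that $m\le 3|P|$ and $m\equiv|P|\pmod 2$. Let $W_P\subset\Sigma_m$ be the stabilizer of $P$, and put
$$I_P(g):=\big(H(g)^{\langle m\rangle}\otimes\sgn\big)^{W_P}.$$
This is a free $R$-module. For instance, if $P$ consists of $k$ triples of weight $0$, then $I_P(g)\otimes\Q$ is the top weight part of $\bigwedge^k(\bigwedge^3H_\Z)\otimes\Q$ that appears in \cite{Lin}. We define
$$M_b(g):=\bigoplus_{|P|=b}I_P(g)\ \oplus\bigoplus_{\substack{p\le d\le b\\ d\equiv3\ (\mathrm{mod}\ 4)}}\ \bigoplus_{|P|=b-d}\bH(g)\otimes I_P(g),$$
where $P$ runs over weighted partitions up to isomorphism, for all $m$.

Finally, let $B_k$ be the Bernoulli numbers, so that $B_{12}=-691/2730$ and $B_k=0$ for odd $k\ge3$. Consider the product of Eilenberg--Mac Lane spaces
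$$Y:=\prod_{k=1}^{(p-3)/2}K(R,4k)\times K(\Pi_k,4k-3),\qquad \Pi_k:=R/B_{2k}R\ \oplus\ \big(K_{4k-2}(\Z)\otimes R\big).$$
The two summands of $\Pi_k$ are finite groups of the same order \cite[Chapter VI]{Wei}. By Kummer's criterion, the groups $\Pi_k$ all vanish exactly when $p$ is regular.

\subsection{Results}
Our first theorem answers Question 1 at all primes except $3$ and $5$.

\begin{theorem}\label{theorem1}
Let $p\ge7$ be a prime, and let $d$ be whichever of $p$ and $p+2$ is congruent to $3$ modulo $4$. For $g\gg0$, the group $H_d(\I_g^1;\Z)$ contains $(\Z/p)^{2g}$. If $p$ is regular, this is all of its $p$-torsion, and there is no $p$-torsion in lower degrees.
\end{theorem}

Thus the maps $\psi_n$ cannot all be made stably injective by inverting finitely many primes. Theorem \ref{theorem1} follows from our main result, which answers Question 2 at every prime $p\ge n/2+3$.

\begin{theorem}\label{theorem2}
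Let $p\ge5$, $n\le2p-6$ and $g\gg0$. There is an isomorphism of $R$-modules
$$H_n(\I_g^1;R)\cong\bigoplus_{a+b=n}H_a\big(Y;M_b(g)\big).$$
As a $G_g$-module, the right side is the associated graded of a finite filtration of the left side.
\end{theorem}

To deduce Theorem \ref{theorem1}, note that $d\le 2p-6$ for $p\ge7$, and that $K(R,4k)$ has torsion-free homology in degrees below $2p$. In the same way we see that for $n\le4$ the group $H_n(\I_g^1;\Z[1/6])$ is stably torsion-free. The table gives the first $p$-torsion for a few primes.

\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
$p$&7&11&13&103&691&3617\\ \hline
Degree&7&11&15&45&21&29\\ \hline
Group&$(\Z/7)^{2g}$&$(\Z/11)^{2g}$&$(\Z/13)^{2g}$&$(\Z/103)^2$&$(\Z/691)^2$&$(\Z/3617)^2$\\ \hline
\end{tabular}
\end{center}

Our last result answers Question 3 modulo every odd prime, with no restriction on the degree.

\begin{theorem}\label{theorem3}
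Let $p$ be an odd prime, $i\ge1$ and $g\gg0$. The class $\kappa_i\in H^{2i}(\I_g^1;\Fp)$ is nonzero if and only if $i\le p-3$ and $p$ divides the numerator of $B_{i+1}$. For $i\le p-3$, the submodule of $H^{2i}(\I_g^1;R)$ generated by $\kappa_i$ is isomorphic to $R/B_{i+1}R$.
\end{theorem}

In particular, $p$ is regular if and only if all odd MMM classes stably vanish modulo $p$ on the Torelli group.

\begin{remark}
The classes $\kappa_i$ are pulled back from the Torelli group $\I_g$ of the closed surface, where the odd ones are also torsion. So the nonvanishing statement holds there too, and for example $H_{21}(\I_g;\Z)$ has $691$-torsion for $g\gg0$.
\end{remark}

\begin{remark}
The bounds implicit in ``$g\gg0$'' depend on $p$ and are not effective, since we use a Noetherian property. We do not know whether there is stable $3$- or $5$-torsion.
\end{remark}

The proofs use a fibre sequence $X\to B\I^1_\infty\to F$, where $F$ measures the difference between the stable homology of $\Gamma_g$ and that of $G_g$. The base accounts for $Y$. We recover the homology of the fibre from the twisted homology of the mapping class group, by means of a Nakayama lemma for representations of $\Sp_\infty(\Z)$ (Lemma \ref{lemmaNakayama}). The modules $I_P$ have unexpected higher homology when $P$ contains $p$ triples of weight $0$ (Lemma \ref{lemmaTate}). A parity argument shows that this homology has to be cancelled, and that forces the torsion in $M_b(g)$.

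\begin{remark}
Recovering the cohomology of a Torelli group from twisted cohomology is the strategy of Kupers and Randal-Williams \cite{KRW}, who work rationally and use semisimplicity. Spaces like $F$ were used by Ebert and Randal-Williams \cite{ERW} in high dimensions, and by Calegari \cite{Cal} for congruence subgroups. The closest earlier result in characteristic $p$ is Randal-Williams' computation \cite{RW} of the stable cohomology of congruence subgroups of $\mathrm{SL}_n(\Z)$ in degrees below $p$, where irregular primes also appear. Our use of traceless tensors as test modules is modelled on stable representation theory in characteristic zero \cite{SS}. The divisibility of the $\kappa_i$ on the full mapping class group was determined by Galatius, Madsen and Tillmann \cite{GMT}.
\end{remark}

\subsection{Structure of the paper}
Section \ref{secRep} develops the representation theory. In Section \ref{secSpaces} we construct $X$ and $F$, identify $F$ in low degrees, and set up the spectral sequence that computes the homology of $X$. Theorem \ref{theorem2} is proved in Section \ref{secProof2}, and Theorem \ref{theorem3} in Section \ref{secProof3}.

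\section{Representations of the infinite symplectic group}\label{secRep}

We write $\Gamma$, $\I$, $G$, $H$, $\bH$ and $I_P$ for the colimits as $g\to\infty$. The module $H$ has a symplectic basis $a_1,b_1,a_2,b_2,\dots$, and we call each pair $a_s,b_s$ a \textit{handle}. Let $G^{(g)}\subset G$ be the pointwise stabilizer of $H(g)$. An $R[G]$-module is \textit{smooth} if each vector is fixed by some $G^{(g)}$.

\subsection{Tame modules}
An \textit{SI-module} is a sequence of $R[G_g]$-modules $V(g)$ with equivariant maps $V(g)\to V(g+1)$, such that the second factor of $G_g\times G_h\subset G_{g+h}$ acts trivially on the image of $V(g)$. We freely replace finitely many initial terms by zero. An SI-module is \textit{tame} if it is finitely generated, each $V(g)$ is finitely generated over $R$, and there is an $N$ such that $(t-1)^N$ acts as zero for all $g$ and all transvections $t\in G_g$. An $R[G]$-module is \textit{tame} if it is the colimit of a tame SI-module.

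We need two known results. For $g\ge2$, the $\ell$th powers of transvections generate the level $\ell$ congruence subgroup of $G_g$ \cite{Men}. Also, over any Noetherian coefficient ring, a finitely generated SI-module on which these subgroups act trivially is Noetherian \cite{PS}. Since $(t-1)^{p^r}\equiv t^{p^r}-1$ modulo $p$, a tame SI-module killed by $p$ is of this kind, with $\ell$ a power of $p$.

\begin{lemma}\label{lemmaTame}
\begin{enumerate}
\item Tame SI-modules are closed under submodules, quotients, extensions and tensor products.
\item If a tame SI-module has colimit $V$, then for $g\gg0$ its $g$th term is the $R[G_g]$-span of any given finite generating set of $V$. Thus $V\mapsto(V(g))_{g\gg0}$ is a well-defined functor on tame $R[G]$-modules, and it is exact.
\item Tame $R[G]$-modules are closed under submodules, quotients, tensor products, and those extensions that are smooth.
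\end{enumerate}
\end{lemma}

\begin{proof}
(1) Quotients and extensions are clear. Any $k$ integral vectors can be moved into $H(k)$ by a symplectic transformation, so a tensor product is generated in bounded genus and is tame. For $V'\subset V$, use the $p$-adic filtration of $V$ and the induced filtration of $V'$. Then $\mathrm{gr}\,V$ is a finitely generated SI-module over $\Fp[x]$, so it is Noetherian. Choose a finitely generated $V''\subset V'$ with $\mathrm{gr}\,V''=\mathrm{gr}\,V'$. Then $V'(g)\subset\bigcap_s(V''(g)+p^sV(g))=V''(g)$.

(2) The kernels of the maps $V(g)\to V$ form a finitely generated SI-module with colimit zero, so they vanish for $g\gg0$. Two finite generating sets of $V$ have the same $R[G_g]$-span for $g\gg0$. For exactness, note that if $V'\subset V$ then $V'\cap V(g)$ is a tame SI-module with colimit $V'$.

(3) Only extensions remain. Let $V$ be a smooth extension of $V''$ by $V'$, both tame. The $R[G_g]$-spans $V(g)$ of a finite generating set form an SI-module. The image of $V(g)$ in $V''$ is finitely generated over $R$, and hence finitely presented over $R[G_g]$. So $V(g)\cap V'$ is finitely generated over $R[G_g]$ and lies in some $V'(h)$. Hence $V(g)$ is finitely generated over $R$.
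\end{proof}

\subsection{Traceless tensors}
A \textit{matching} $\mu$ is a set of disjoint pairs in $\{1,\dots,n\}$. Let $N_j\subset H^{\otimes n}$ be the joint kernel of the contractions along matchings with $j+1$ pairs, so that $N_0=\tl n$.

\begin{lemma}\label{lemmaFiltration}
The contractions give an isomorphism $N_j/N_{j-1}\cong\bigoplus_{|\mu|=j}\tl{n-2j}$. The same holds for the induced filtration of $\tl{n_1}\otimes\dots\otimes\tl{n_r}$, where we now use only matchings with no pair inside one of the $r$ blocks.
\end{lemma}

\begin{proof}
The map is injective by definition. Given $\mu$ and a traceless tensor $x$, insert tensors $a_s\otimes b_s$ into $x$ at the pairs of $\mu$, using distinct handles that do not occur in $x$. The result contracts to $x$ along $\mu$, and to zero along every pair that is not in $\mu$.
\end{proof}

We call \textit{standard} the modules in the smallest class that contains all $\tl n$, $n\ge0$, and is closed under extensions and direct summands. By the lemma, tensor products of standard modules are standard.

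\begin{proposition}\label{propDjament}
For $n>0$ and $i\le2p-2$ we have $H_i(G;\tl n)=0$.
\end{proposition}

\begin{proof}
Let $\mathbf P$ be the category of finitely generated free abelian groups, and let $\Alt(A)$ be the set of alternating forms on $A$. Djament \cite{Dja} proved that for a polynomial functor $\Psi$ on $\mathbf P$,
$$\operatorname*{colim}_gH_*(G_g;\Psi(\Z^{2g}))\cong\Tor_*^{G\times\mathbf P}(\Z[\Alt],\Psi),$$
where $G$ acts trivially on the right. We recall how to evaluate this for $\Psi(A)=R\otimes A^{\otimes n}$.

By adjunction, $\Tor^{\mathbf P}_*(\Z[\Alt],\Psi)$ is the Tor over $\mathbf P^n$ of $A_1\otimes\dots\otimes A_n$ with
$$R[\Alt(A_1\oplus\dots\oplus A_n)]=\bigotimes_iR[\Alt(A_i)]\otimes\bigotimes_{i<j}R[A_i^*\otimes A_j^*].$$
Splitting each factor into $R$ and its augmentation ideal gives a sum over graphs on $\{1,\dots,n\}$, with loops allowed. A graph with an isolated vertex contributes nothing, since the constant functor is represented by $0$. Neither does a graph in which two edges or loops meet: by Pirashvili's lemma, an additive functor has no Tor with a tensor product of two reduced functors (see \cite{FFPS}). An isolated loop contributes nothing, since $-\mathrm{id}_{A_i}$ acts with opposite signs on the two arguments.

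Only perfect matchings remain. Each of their edges contributes, as a derived tensor factor, the Mac Lane homology $\Tor_*^{\mathbf P}(A^*,A)\otimes R$. This is $R$ in degree $0$, is $R/k$ in degree $2k-1$, and vanishes otherwise, by B\"okstedt's theorem (see \cite{FP}). So for $i\le2p-2$, the module $H_i(G;H^{\otimes n})$ is a sum of copies of the finitely generated module $H_i(G)$, one for each perfect matching.

The map $N_j\to N_j/N_{j-1}$ is onto in homology. Indeed, any class comes from some finite genus $g$, and inserting the handles $g+1,\dots,g+j$ gives a $G_g$-equivariant lift. Hence $H_i(G;H^{\otimes n})$ is filtered with quotients $H_i(G;N_j/N_{j-1})$. For $n$ odd, the whole module is zero. For $n$ even, the quotient with $j=n/2$ is isomorphic to the whole module, so the other quotients vanish.
\end{proof}

For an $R[G]$-module $V$ we put $\partial_nV:=(V\otimes\tl n)_G$. This functor is right exact.

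\begin{lemma}\label{lemmaAdjoint}
For $V$ smooth and $A$ any $R$-module, the intersection pairing gives an isomorphism
$$\Hom_G(V,A\otimes H^{\otimes n})\cong\Hom_R(\partial_nV,A).$$
\end{lemma}

\begin{proof}
We must show that $A\otimes H^{\otimes n}$ is the module of smooth vectors in $\Hom_R(\tl n,A)$. For this it suffices to see that projection identifies $(\tl n)_{G^{(g)}}$ with $H(g)^{\otimes n}$.

Write $H=H(g)\oplus H'$, and filter $\tl n$ by the least number of factors from $H'$ that occurs in a tensor. The $s$th quotient embeds in $\bigoplus_{|S|=s}H(g)^{\otimes S^c}\otimes H'^{\langle S\rangle}$. This embedding is onto. Given $x\otimes y$, choose an anti-isometry $\iota$ from $H(g)$ onto handles of $H'$ that do not occur in $y$; then $(1+\iota)^{\otimes S^c}x\otimes y$ is a traceless lift. The quotients with $s>0$ have no $G^{(g)}$-coinvariants, by Proposition \ref{propDjament}.
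\end{proof}

\subsection{A Nakayama lemma}
The next lemma takes the place of semisimplicity.

\begin{lemma}\label{lemmaNakayama}
If $V$ is a tame $R[G]$-module and $\partial_nV=0$ for all $n\ge0$, then $V=0$.
\end{lemma}

\begin{proof}
Suppose that $V\ne0$. By Lemma \ref{lemmaFiltration}, it is enough to find a nonzero invariant pairing $V\otimes H^{\otimes n}\to\Fp$ for some $n$. We may replace $V$ by any nonzero quotient. Since $V=pV$ would imply $V(g)=pV(g)$ for large $g$, we may assume that $pV=0$. Choose generators $v_1,\dots,v_s$ fixed by $G^{(d)}$, and put $E:=\bH(d)$.

We first map $V$ to a module of functions. Let $g$ be large. A simple quotient of $V(g)$ is a module over some $\Sp_{2g}(\Z/p^r)$. Normal $p$-subgroups act trivially on it, so it is a module over $\Sp_{2g}(\Fp)$. It is self-dual, by Steinberg's restriction theorem and because the Weyl group contains $-1$. Some $v_i$ gives a nonzero vector in it that is fixed by $\Sp(E^\perp)$, so it also has a nonzero invariant functional. Frobenius reciprocity gives a nonzero $G_g$-map from $V(g)$ to the $\Fp$-valued functions on $\Hom(E,\bH(g))$.

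The images of the $v_i$ are constant on $\Sp(E^\perp)$-orbits. By Witt's theorem, the orbit of $(x',x''):E\to E\oplus E^\perp$ is determined by $x'$, the kernel of $x''$, and the form pulled back by $x''$. The set of orbits is therefore finite, and is the same for all $3d\le g\le\infty$. So one $s$-tuple of functions on this set occurs for infinitely many $g$. Every relation among the $v_i$ holds in $V(g)$ for large $g$, so this tuple defines a nonzero $G$-map from $V$ to the functions on $\Hom(E,\bH)$. We replace $V$ by its image.

Next we extract polynomial functions, that is, functions whose iterated differences of some order vanish. For a subspace $A\subset E$ and a linear map $u:A\to\bH$, let $\mathbb A_u$ be the affine space of extensions of $u$ to $E$. If $u(A)\subset\bH(e)$, call $x\in\mathbb A_u$ \textit{$e$-generic} when $x^{-1}(\bH(e))=A$. Suppose that $f\in V$ is fixed by $G^{(e)}$. By Witt's theorem, its value at an $e$-generic point $x$ depends only on the component of $x$ in $\bH(e)$ and on the pulled back form. These are finitely many linear and quadratic functions of $x$. So $f$ agrees on $e$-generic points with a polynomial function $f_u$ on $\mathbb A_u$.

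The function $f_u$ is unique and independent of $e$. To see this, let $\phi$ have degree less than $k$ and vanish on $e$-generic points. Given $x$, choose injections $y_1,\dots,y_k:E/A\to\bH$ into disjoint sets of handles that occur neither in $x$ nor in $\bH(e)$. The identity $\sum_{J}(-1)^{|J|}\phi(x+\sum_{j\in J}y_j)=0$ then gives $\phi(x)=0$. It follows that $f\mapsto(f_u)_u$ is linear and equivariant. Moreover, for $f$ fixed by $G^{(e)}$ and any $x$,
\begin{equation}\label{eqGeneric}
f(x)=f_{x|_{A'}}(x),\qquad\text{where }A'=x^{-1}(\bH(e)).
\end{equation}

By (\ref{eqGeneric}), some $f_u$ is nonzero. Fix $A$ of minimal dimension for which this happens, over all $f\in V$. If $f$ is fixed by $G^{(e)}$ and $u(A)\not\subset\bH(e)$, then (\ref{eqGeneric}) and minimality show that $f$ vanishes on the $e'$-generic points of $\mathbb A_u$ for large $e'$, so $f_u=0$. Hence each $f$ has only finitely many nonzero $f_u$ with $u\in\Hom(A,\bH)$.

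As $V$ is finitely generated, the degrees of these $f_u$ have a maximum $k$. Let $\beta_{f,u}$ be the $k$th difference of $f_u$, which is a multilinear form on $\Hom(E/A,\bH)$. The equivariant map
$$f\mapsto\sum_uu^{\otimes l}\otimes\beta_{f,u}$$
is nonzero for some $l\ge0$, because any function on a finite set of vectors is the restriction of a polynomial. After we choose bases of $A$ and $E/A$, one of its components gives a nonzero invariant pairing $V\otimes H^{\otimes(l+k)}\to\Fp$.
\end{proof}

\section{Plus constructions and twisted MMM classes}\label{secSpaces}

\subsection{Finite generation}
Gaifullin \cite{Gai} proved that for $g\ge k+2$, the group $H_k(\I_g^1;\Z)$ is finitely generated and is annihilated by $(t-1)^{k+1}$ for every transvection $t$. These groups form an SI-module, since the factors of $\Gamma_g\times\Gamma_h\subset\Gamma_{g+h}$ commute.

\begin{proposition}\label{propTame}
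The SI-module $g\mapsto H_k(\I_g^1)$, $g\ge k+2$, is tame.
\end{proposition}

\begin{proof}
Choose a power $\ell$ of $p$ such that the level $\ell$ subgroup $G_g(\ell)$ acts trivially on $H_j(\I_g^1;\Fp)$ whenever $j\le k\le g-2$. Let $\Gamma_g(\ell)$ be its preimage in $\Gamma_g$. In the rows $j\le k$, the Hochschild--Serre spectral sequence takes the form
$$H_i(G_g(\ell);\Fp)\otimes H_j(\I_g^1;\Fp)\Rightarrow H_{i+j}(\Gamma_g(\ell);\Fp).$$
Putman and Sam \cite{PS} proved that the homology groups of $G_g(\ell)$ and of $\Gamma_g(\ell)$ form finitely generated SI-modules, so with $\Fp$-coefficients they are tame. Induction on $j$ and Lemma \ref{lemmaTame} show that $H_j(\I_g^1;\Fp)$ is tame for $j\le k$. So its submodule $H_k(\I_g^1)/p$ is finitely generated. Lifts of its generators generate $H_k(\I_g^1)$, by the usual Nakayama lemma in each genus.
\end{proof}

\subsection{The spaces $X$ and $F$}
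For a space $Z$ with perfect fundamental group, let $Z^+$ be its Bousfield--Kan $R$-completion, which is the $p$-localization of the plus construction. It is simply connected, it is functorial, and it preserves products and sequential homotopy colimits up to equivalence. The map $Z\to Z^+$ is an isomorphism on $R$-homology, so its homotopy fibre is $R$-acyclic. Taking homotopy fibres in the lower right square below, we get a diagram whose rows and columns are fibre sequences:
\begin{equation}\label{eqDiagram}
\begin{tikzcd}[row sep=small]
X\arrow[r]\arrow[d]&B\I\arrow[r]\arrow[d]&F\arrow[d]\\
A\Gamma\arrow[r]\arrow[d]&B\Gamma\arrow[r]\arrow[d]&B\Gamma^+\arrow[d]\\
AG\arrow[r]&BG\arrow[r]&BG^+.
\end{tikzcd}
\end{equation}
It is the homotopy colimit of the analogous diagrams in genus $g\ge3$. By Johnson's theorem $H_1(\I_g^1)_{G_g}=0$, so $H_2(\Gamma_g)\to H_2(G_g)$ is onto. Hence $F$ is simply connected and $X$ is connected, and the same holds in finite genus.

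As in \cite[Section 4]{Lin}, we use the product given by boundary connected sum. The inclusion $\Gamma_g\times\Gamma_h\subset\Gamma$ induces a map from the product of the diagrams of genus $g$ and $h$ to (\ref{eqDiagram}). If $g$ is fixed and $h\to\infty$, the second factor induces equivalences on $B\Gamma^+$, $BG^+$ and $F$, by homological stability.

\begin{lemma}\label{lemmaX}
The action of $\pi_1(AG)$ on $X_b:=H_b(X)$ factors through $G$ and makes $X_b$ a tame module. The Serre spectral sequence of $X\to B\I\to F$ is equivariant, with trivial action on the base.
\end{lemma}

\begin{proof}
The group $\pi_1(AG)$ is an extension of $G$ by $\pi_2(BG^+)$. The product map shows that a homology class of $X$ coming from genus $g$ is fixed by the loops coming from the second factor. As $h\to\infty$, these loops exhaust the preimage of $G^{(g)}$. So the action factors through $G$ and is smooth, for any constant coefficients.

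The homotopy fibre of $B\Gamma\to BG^+$ maps to $AG\times F$ with fibre $X$. This exhibits the top row as a family of fibre sequences over $AG$ with constant base, which gives the equivariance. The kernel of $X_b\to H_b(\I)$ is thus filtered by subquotients of modules $H_a(F;X_j)$ with $j<b$. Since $F$ has finitely generated homology over $R$, tameness follows by induction from Proposition \ref{propTame} and Lemma \ref{lemmaTame}.
\end{proof}

For an $R[G]$-module $V$ we write $L_i(V):=H_i(AG;V)$, so that $L_0(V)=V_G$. Since $BG^+$ is simply connected, $L_*(V)$ and $H_*(G;V)$ are first nonzero in the same degree. Proposition \ref{propDjament} and the acyclicity of $AG$ therefore show that, for standard $V$,
\begin{equation}\label{eqStandard}
L_0(V)\text{ is free of finite rank, and }L_i(V)=0=L_i(V/p)\text{ for }0<i\le2p-2.
\end{equation}

\subsection{Twisted MMM classes}
Let $\pi:\mathcal C\to B\Gamma_g$ be the universal bundle of closed surfaces obtained by capping off the boundary with a disk, and let $e$ be its vertical Euler class. Then $\kappa_i=\pi_!(e^{i+1})$. Let $\epsilon\in H^1(\mathcal C;H(g))$ be the class that restricts to the identity of $H(g)$ on a fibre and to zero on the section given by the disk.

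For a weighted partition $P$ of $\{1,\dots,m\}$, multiplying the classes $\pi_!(e^w\epsilon^{\otimes S})$ of its parts gives a class $\kappa_P\in H^{|P|}(\Gamma_g;H(g)^{\otimes m})$. By graded commutativity, the signs can be chosen so that
\begin{equation}\label{eqKappa}
\sigma\kappa_P=\sgn(\sigma)\kappa_{\sigma P}\quad(\sigma\in\Sigma_m),\qquad\kappa_P\cup\kappa_{P'}=\kappa_{P\sqcup P'}.
\end{equation}
These classes are compatible with stabilization, since a trivial handle contributes to a fibre integral only in degree $0$. We lift them to classes $\kappa_P\in H^{|P|}(\Gamma;H^{\otimes m})$. Cap products do not depend on the choice of lifts.

Kawazumi \cite[Theorem 1.B]{Kaw} proved that, in a stable range, $H^*(\Gamma_g;H_\Z^{\otimes n})$ is a free $H^*(\Gamma_g;\Z)$-module. A basis is indexed by pairs consisting of a matching $\mu$ and a weighted partition $P$ of the unmatched points. The corresponding basis element is $\kappa_P$ with the symplectic form inserted along $\mu$.

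Let $\cP_{n,b}$ be the free $R$-module with a basis element $[P]$ for each weighted partition of $\{1,\dots,n\}$ of degree $b$, with the action $\sigma[P]=\sgn(\sigma)[\sigma P]$. It is zero unless $n\equiv b\pmod2$.

\begin{proposition}\label{propKawazumi}
Evaluating the classes $\kappa_P$ gives an isomorphism $H_b(A\Gamma;\tl n)\cong\cP_{n,b}$.
\end{proposition}

\begin{proof}
Dualize Kawazumi's theorem and let $g\to\infty$. We find that contraction along $\mu$, followed by cap product with $\kappa_P$, gives a quasi-isomorphism
$$C_*(\Gamma;H^{\otimes n})\to\bigoplus_{(\mu,P)}C_{*-|P|}(\Gamma).$$
Filter the source by the $N_j$ and the target by $|\mu|$. The graded pieces are sums of the maps $\theta_m:C_*(\Gamma;\tl m)\to\bigoplus_PC_{*-|P|}(\Gamma)$ with $m\le n$. By induction on $n$, every $\theta_n$ is a quasi-isomorphism.

Cap products are compatible with the Serre filtration over $B\Gamma^+$. As this base is simply connected, the lowest nonzero homology group of the mapping cone over the fibre $A\Gamma$ would survive to the mapping cone of $\theta_n$. So the corresponding map for $A\Gamma$ is also a quasi-isomorphism. It remains to recall that $A\Gamma$ is acyclic.
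\end{proof}

For a standard module $V$, the left column of (\ref{eqDiagram}) gives a spectral sequence
\begin{equation}\label{eqSS}
E^2_{i,j}(V)=L_i(X_j\otimes V)\Rightarrow H_{i+j}(A\Gamma;V).
\end{equation}
For $V=\tl n$, its edge map $\partial_nX_b\to\cP_{n,b}$ corresponds under Lemma \ref{lemmaAdjoint} to
$$\Theta_n:X_b\to\cP_{n,b}\otimes H^{\otimes n},\qquad x\mapsto\sum_P[P]\otimes\langle\kappa_P,x\rangle.$$
By (\ref{eqKappa}), the values of $\Theta_n$ are $\Sigma_n$-invariant. We put $U_b:=\bigoplus_n\cP_{n,b}\otimes H^{\otimes n}$, and we write $D_b$ for the image and $T_b$ for the kernel of $(\Theta_n)_n:X_b\to U_b$.

\subsection{The homotopy type of $F$}

\begin{proposition}\label{propF}
There is a $(2p-5)$-connected map $F\to Y$. For $2k\le p-3$, the class $\kappa_{2k}$ on $F$ is pulled back from the fundamental class of $K(R,4k)$, and $\kappa_{2k-1}$ is pulled back from a generator of
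$$\operatorname{Ext}_R(R/B_{2k}R,R)\subset H^{4k-2}\big(K(R/B_{2k}R,4k-3);R\big).$$
\end{proposition}

\begin{proof}
By the Madsen--Weiss theorem \cite{MW}, $B\Gamma^+$ is the $p$-localization of $\Omega^\infty_0\mathbb{CP}^\infty_{-1}$. This spectrum has one cell in each even dimension $\ge-2$, and its $p$-local Hurewicz map is an isomorphism in degrees at most $2p-6$. So the map
$$(\kappa_j)_j:B\Gamma^+\to Z:=\prod_{j=1}^{p-3}K(R,2j)$$
is $(2p-5)$-connected. In particular, $H^*(\Gamma;R)$ is torsion-free in degrees at most $2p-6$.

The homotopy groups of $BG^+$ are known from Karoubi's work; see \cite[Section 1.2]{FGV}. They vanish in degrees congruent to $0$ or $1$ modulo $4$. In degree $4k-1$ we get $K_{4k-1}(\Z)\otimes R$, which is zero unless $p-1$ divides $2k$ \cite[Chapter VI]{Wei}. In degree $4k-2$, the class $\mathrm{ch}_{2k-1}$ of the Hodge bundle and the inclusion $G\subset\mathrm{GL}_\infty(\Z)$ give an isomorphism with $R\oplus(K_{4k-2}(\Z)\otimes R)$.

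A $p$-local spectrum with homotopy concentrated in degrees $1,\dots,2p-5$ is a product of Eilenberg--Mac Lane spectra. Applying this to a truncation of $K(\Z)$, and noting that $\mathrm{ch}_{2k-1}$ is $p$-integral for $2k\le p-3$, we get a map
$$BG^+\to Z':=\prod_{k=1}^{(p-3)/2}K\big(R\oplus(K_{4k-2}(\Z)\otimes R),\,4k-2\big)$$
that is an isomorphism on $\pi_i$ for $i\le2p-5$.

On $B\Gamma^+$ we have Mumford's formula $\mathrm{ch}_{2k-1}=\pm\frac{B_{2k}}{(2k)!}\kappa_{2k-1}$ \cite{Mum}, which holds over $R$ by torsion-freeness. The $K$-theory components are null on $B\Gamma^+$. Indeed, $\Gamma\to\mathrm{GL}_\infty(\Z)$ factors through the stable automorphism group of free groups. That group has the homology of $\Sigma_\infty$ \cite{Gal}, and so has no reduced $R$-homology below degree $2p-3$.

Thus $B\Gamma^+\to Z'$ factors up to homotopy through the map $Z\to Z'$ given by $(\pm B_{2k}/(2k)!,0)$ in degree $4k-2$. The homotopy fibre of this map is $Y$, with the stated classes. The five lemma finishes the proof.
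\end{proof}

\section{Proof of Theorem \ref{theorem2}}\label{secProof2}

We first compute the homology of $X$, and then show that the Serre spectral sequence over $F$ degenerates in our range.

\subsection{The homology of $X$}
We identify
$$I_{m,b}:=(\cP_{m,b}\otimes\tl m)^{\Sigma_m}=\bigoplus_PI_P,$$
where $P$ runs over the $\Sigma_m$-orbits of weighted partitions of degree $b$. Let $P_0$ be the weighted partition consisting of $p$ triples of weight $0$, which has degree $p$. The following lemma is a calculation in Tate cohomology, and we postpone its proof to Section \ref{secTate}.

\begin{lemma}\label{lemmaTate}
Let $P$ be a weighted partition of degree $b\le2p-6$, and let $V$ be standard.
\begin{enumerate}
\item If $b<p-2$, then $I_P$ is standard.
\item The module $L_0(I_P\otimes V)$ is free. We have $\partial_nI_{m,b}=0$ for $n\ne m$, and the map $\partial_mI_{m,b}\to\cP_{m,b}$ given by Lemma \ref{lemmaAdjoint} is an isomorphism.
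\item Let $0<i\le p-2$. Then $L_i(I_P\otimes V)=0$ unless $i\equiv-p\pmod4$ and $P=P_0\sqcup P'$ for some $P'$. In that case there are isomorphisms
$$L_i(I_P\otimes V)\cong L_i(I_{P_0}\otimes I_{P'}\otimes V),\qquad L_i(I_{P_0}\otimes V)\cong L_0(\bH\otimes V).$$
The first is induced by the inclusion $I_P\subset I_{P_0}\otimes I_{P'}$, and the second is natural in $V$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{propX}
Let $b\le2p-6$.
\begin{enumerate}
\item The module $D_b$ has a finite filtration with quotients $I_{m,b}$, $m\ge0$. As an $R$-module it is a direct summand of $U_b$.
\item There is a $G$-isomorphism $T_b\cong\bigoplus_d\bH\otimes D_{b-d}$, where the sum is over $p\le d\le b$ with $d\equiv3\pmod4$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $b$, starting from $X_0=D_0=R$. Throughout the proof $V=\tl n$, and $E^r_{i,j}$ refers to (\ref{eqSS}).

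\textit{Step 1: the edge map.} Let $j<b$, $i>0$ and $i+j\le b+2$. By induction and Lemma \ref{lemmaTate}(1), the module $T_j\otimes V$ is the reduction modulo $p$ of a standard module. So by (\ref{eqStandard}), the map
$$E^2_{i,j}\to L_i(D_j\otimes V)$$
is injective, and it is bijective for $i\ge2$. As $i+j\le2p-4$, either $D_j$ is standard or $i\le p-2$. Lemma \ref{lemmaTate} therefore shows that
\begin{equation}\label{eqParity}
L_i(D_j\otimes V)\text{ is finite, and is zero unless }j\ge p,\ \ i\equiv-p\ (\mathrm{mod}\ 4),\ \ j\equiv n\ (\mathrm{mod}\ 2).
\end{equation}
For the last condition, note that $-1\in G_g$ acts on any given element of $\bH\otimes I_{P'}\otimes V$ by $(-1)^{1+|P'|+n}$ once $g$ is large, and that $|P'|=j-p$.

In particular, these terms $E^2_{i,j}$ vanish when $i+j\equiv n\pmod2$. By Proposition \ref{propKawazumi}, the abutment vanishes in degrees of the other parity. Hence $E^\infty_{i,b-i}=0$ for $i>0$, and the edge map $\partial_nX_b\to\cP_{n,b}$ is onto with finite kernel.

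\textit{Step 2: the module $D_b$.} Put $X_b^m:=\bigcap_{k<m}\ker\Theta_k$. We show by induction on $m$ that $\Theta_m(X_b^m)=I_{m,b}$. By Step 1 and Lemma \ref{lemmaAdjoint}, every $G$-map $X_b\to H^{\otimes k}$ factors through $\Theta_k$. So the contractions of $\Theta_m$ vanish on $X_b^m$, and $\Theta_m(X_b^m)\subset I_{m,b}$. The quotient $X_b/X_b^m$ is filtered by the $I_{k,b}$ with $k<m$, so $\partial_m$ vanishes on it. Therefore
$$\partial_mX_b^m\to\partial_mI_{m,b}\cong\cP_{m,b}$$
is onto. The functors $\partial_k$ with $k\ne m$ vanish on $I_{m,b}$. Lemma \ref{lemmaNakayama} now shows that $X_b^m\to I_{m,b}$ has zero cokernel.

This gives the filtration in (1). It also shows that $\partial_nD_b\to\cP_{n,b}$ is an isomorphism, and that (\ref{eqParity}) holds for $(i,j)=(1,b)$. The module $U_b/D_b$ is filtered by the modules $(\cP_{m,b}\otimes H^{\otimes m})/I_{m,b}$. These embed in free $R$-modules and so are free. This proves (1).

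\textit{Step 3: the groups $\partial_nT_b$.} By Step 2, the image of $L_0(T_b\otimes V)$ in $E^2_{0,b}$ is the kernel of the edge map. So the submodules $\Phi_0:=0$ and
$$\Phi_i:=\ker\big(L_0(T_b\otimes V)\to E^{i+1}_{0,b}\big),\qquad i\ge1,$$
exhaust $L_0(T_b\otimes V)$. We claim that the connecting map for $i=1$, and the differential $d^i$ for $i\ge2$, give isomorphisms
\begin{equation}\label{eqPhi}
L_i(D_{b+1-i}\otimes V)\cong\Phi_i/\Phi_{i-1}.
\end{equation}
If $n\not\equiv b\pmod 2$, the left side vanishes by (\ref{eqParity}), and hence so does the right side. Suppose that $n\equiv b\pmod2$. In total degrees $b$ and $b+2$, the terms in rows $j<b$ then vanish. So $E^2_{i,b+1-i}$ receives no nonzero differential, and can support one only into the zeroth column. It does not survive, because $\cP_{n,b+1}=0$. Thus $d^i$ is injective on it for $i\ge2$, and $E^2_{1,b}=0$. This proves (\ref{eqPhi}).

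\textit{Step 4: construction of the isomorphism.} By (\ref{eqParity}), the only indices that contribute to (\ref{eqPhi}) are $i=d+1-p$ with $d$ as in (2). Fix such a $d$ and $i$, and put $c:=b-d$. Then $i\le p-5$ and $c\le p-6$, so $X_c=D_c$ is standard. By Lemma \ref{lemmaTate}(3), the inclusion $I_{P_0}=I_{3p,p}\subset D_p$ gives a natural isomorphism
\begin{equation}\label{eqDp}
L_i(D_p\otimes V')\cong L_0(\bH\otimes V')\qquad\text{for standard }V'.
\end{equation}
In degree $d$ and with $n=1$, the top quotient of the filtration of Step 3 is thus
$$\partial_1T_d\twoheadrightarrow L_i(D_p\otimes H)\cong L_0(\bH\otimes H)=\Fp .$$
By Lemma \ref{lemmaAdjoint}, this surjection is induced by a $G$-map $w_d:T_d\to\bH$.

Let $u:=\sum_{|P|=c}[P]\otimes\kappa_P\in H^c(\Gamma;U_c)$. Since $X_{c-1}$ is free, the restriction of $u$ to $X$ comes from $H^c(X;D_c)$. Cap product with it gives $G$-maps $\Delta:X_{j+c}\to X_j\otimes D_c$, and by (\ref{eqKappa}),
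\begin{equation}\label{eqCoproduct}
(\kappa_{P_1}\otimes\kappa_{P_2})\circ\Delta=\pm\kappa_{P_1\sqcup P_2}.
\end{equation}
So $\Delta$ maps $T_{j+c}$ to $T_j\otimes D_c$ and induces a map $D_{j+c}\to D_j\otimes D_c$. We define
$$\xi_d:=(w_d\otimes1)\circ\Delta:T_b\to\bH\otimes D_c.$$

By (\ref{eqCoproduct}), the map $D_{p+c}\to D_p\otimes D_c$ respects the filtrations of Step 2. On graded pieces its components are, up to sign and relabelling, the inclusions $I_{P_1\sqcup P_2}\subset I_{P_1}\otimes I_{P_2}$. By Lemma \ref{lemmaTate}(3), the graded map is an isomorphism on $L_i(-\otimes V)$. The adjacent connecting maps are zero, since on the graded pieces $L_{i+1}$ vanishes, $L_i$ is finite, and $L_{i-1}$ is zero or free. Together with (\ref{eqPhi}) and (\ref{eqDp}), this gives isomorphisms
\begin{equation}\label{eqEta}
\Phi_i/\Phi_{i-1}\cong L_i(D_{p+c}\otimes V)\overset{\Delta}{\cong}L_i(D_p\otimes D_c\otimes V)\cong L_0(\bH\otimes D_c\otimes V).
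\end{equation}

\textit{Step 5: comparison.} We claim that the restriction of $\partial_n\xi_d$ to $\Phi_i$ is, up to sign, the projection to $\Phi_i/\Phi_{i-1}$ followed by (\ref{eqEta}).

Let $\phi:U_c\otimes V\to H$ be a $G$-map. Cap product with $u$, followed by $\phi$, is a map of spectral sequences $E^r_{*,*}(V)\to E^r_{*,*-c}(H)$, and on $E^2$ it is induced by $\Delta$ and $\phi$. It is therefore compatible with the filtrations $\Phi_*$ and with (\ref{eqPhi}). By the definition of $w_d$ and the naturality of (\ref{eqDp}), the two maps in the claim agree, up to a sign independent of $\phi$, after composition with
$$\phi_*:L_0(\bH\otimes D_c\otimes V)\to L_0(\bH\otimes U_c\otimes V)\to L_0(\bH\otimes H)=\Fp.$$

It remains to see that the maps $\phi_*$ are jointly injective. The second arrows are, because $L_0(H\otimes U_c\otimes V)$ is free with dual $\Hom_G(U_c\otimes V,H)$. For the first arrow, consider the natural map
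$$L_0(D_c\otimes V'/p)\to L_0(U_c\otimes V'/p).$$
It is injective for $V'=\tl k$, since the isomorphism $\partial_kD_c\cong\cP_{k,c}$ factors through $\partial_kU_c$. Both sides are exact on standard modules $V'$ by (\ref{eqStandard}), so it is injective for $V'=H\otimes V$. This proves the claim.

It follows that $\xi:=(\xi_d)_d:T_b\to\bigoplus_d\bH\otimes D_{b-d}$ induces, on each $\partial_n$, a triangular map with isomorphisms on the diagonal. By Lemma \ref{lemmaNakayama}, $\xi$ is onto. The functor $L_1(-\otimes V)$ vanishes on its target, so $\partial_n\ker\xi=0$ for all $n$. As $\ker\xi$ is tame by Lemma \ref{lemmaX}, it is zero. This proves (2).
\end{proof}

\subsection{Proof of the theorem}\label{secLH}

\begin{proof}[Proof of Theorem \ref{theorem2}, assuming Lemma \ref{lemmaTate}]
We first note that
\begin{equation}\label{eqInvariants}
H_b(X;\Fp)^G=0\qquad\text{for }0<b\le2p-6.
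\end{equation}
Indeed, this module is filtered by $T_b$, $D_b/p$ and $T_{b-1}$. By Proposition \ref{propX}, each of these is filtered by submodules of sums of modules $\bH^{\otimes m}$ with $m>0$. A tensor involves only finitely many handles, so it cannot be invariant unless it is zero.

Consider the Serre spectral sequence of $X\to B\I\to F$ with $\Fp$-coefficients. We show by induction on $a\le2p-5$ that no nonzero differential starts in column $a$. By the induction hypothesis, the target of $d^r$ on the bottom term of this column is $H_{a-r}(F;\Fp)\otimes H_{r-1}(X;\Fp)$. The source has trivial $G$-action, so $d^r=0$ by (\ref{eqInvariants}). Thus $H_a(\I;\Fp)\to H_a(F;\Fp)$ is onto.

Now take any element $f\otimes x$ in column $a$. The class $x$ comes from some genus $g$. By what we just proved, $f$ comes from the homology of the Torelli group in the second factor of $\Gamma_g\times\Gamma_h$, for some $h$. So $f\otimes x$ is the image of a product of two permanent cycles under the product map. This completes the induction.

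In particular, $X_b/p\to H_b(\I;\Fp)$ is injective for $b\le2p-6$. Since $D_b$ is free, there is an $R$-linear retraction $X_b\to T_b$. Since $pT_b=0$, this retraction is induced by a class in $H^b(\I;T_b)$. The map $X_b\to D_b$ is induced by a class in $H^b(\I;D_b)$, obtained from the $\kappa_P$ and an $R$-linear retraction $U_b\to D_b$. As in the Leray--Hirsch theorem, cap products with these classes give a chain map
$$C_*(\I)\to\bigoplus_{b\le2p-6}C_{*-b}(F;T_b\oplus D_b).$$
It induces a map from the Serre spectral sequence over $R$ to a degenerate one, and this map is an isomorphism on the rows $b\le2p-6$ of the $E^2$-page. So the chain map is a homology isomorphism in degrees $n\le2p-6$. In these degrees the Serre filtration of $H_n(\I)$ is $R$-split, and its quotients are the $G$-modules $H_a(F;X_{n-a})$.

By Propositions \ref{propF} and \ref{propX}, we may refine it to an $R$-split filtration by $G$-submodules whose associated graded is the colimit of the right side of the theorem. Both sides of the theorem are tame SI-modules. So Lemma \ref{lemmaTame}(2) gives the required filtration of $H_n(\I_g^1)$ for $g\gg0$.

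Finally, we check that this filtration is still $R$-split. An inclusion of finitely generated $R$-modules splits if it is injective modulo $p^s$ for all $s\le s_0$, where $p^{s_0}$ kills the torsion of its cokernel. In our case $s_0$ can be chosen independently of $g$. For each $s$, the kernels modulo $p^s$ form a tame SI-module with colimit zero, so they vanish for $g\gg0$.
\end{proof}

\subsection{Proof of Lemma \ref{lemmaTate}}\label{secTate}

\begin{proof}[Proof of Lemma \ref{lemmaTate}]
Let $P$ be a weighted partition of $\{1,\dots,m\}$, and put $W:=W_P$ and $Q:=\tl m\otimes\sgn$. The group $W$ is a product of wreath products $\Sigma_r\wr\Sigma_k$, one for each maximal family of $k$ parts with the same size $r$ and the same weight. A part of size $r$ has degree at least $r-2$, and $k$ parts have total degree at least $k$. If $b<p-2$, it follows that $p\nmid|W|$, so $I_P$ is a summand of $\tl m$. This proves (1).

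We next compute the Tate cohomology $\widehat H^t(W;Q)$ for $|t|\le p-2$. It vanishes if $p\nmid|W|$. Otherwise, the bound $b\le2p-6$ shows that a Sylow $p$-subgroup $C$ has order $p$, and that one of the following holds.
\begin{itemize}
\item[(a)] The group $C$ moves $p$ points, which either lie in one part or are singletons of weight $1$. Then $W$ contains the full symmetric group on these points.
\item[(b)] We have $P=P_0\sqcup P'$, and $C$ cyclically permutes the triples of $P_0$.
\end{itemize}
In both cases $\widehat H^t(W;Q)$ is the module of invariants of the normalizer of $C$ in $\widehat H^t(C;Q)$.

We use two observations. First, let $S$ be the set of points moved by $C$. The inclusion $\tl m\subset\tl S\otimes\tl{S^c}$ is an isomorphism on $\widehat H^*(C;-)$. This follows from Lemma \ref{lemmaFiltration}, because $C$ acts freely on the nonempty matchings between $S$ and $S^c$. In the same way, $\tl p\subset H^{\otimes p}$ is an isomorphism on $\widehat H^*(C;-)$.

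Second, for a free $R$-module $A$ we have
$$\widehat H^{2j}(C;A^{\otimes p})=\widehat H^{2j}(C;R)\otimes A/p,\qquad\widehat H^{2j+1}(C;A^{\otimes p})=0,$$
naturally in $A$, by means of $x\mapsto x^{\otimes p}$. Index the factors by $\Fp$. The permutation given by multiplication with $\lambda\in\Fp^\times$ acts on $\widehat H^{2j}$ by $\lambda^{-j}$, and its sign is $\lambda^{(p-1)/2}$. So after twisting by the sign, there are no $\Fp^\times$-invariants for $|2j|\le p-2$. In case (a), this shows that $\widehat H^t(W;Q)=0$ for $|t|\le p-2$.

In case (b), write $(W_0,Q_0)$ and $(W',Q')$ for the pairs associated with $P_0$ and $P'$. Then $p\nmid|W'|$, and the normalizer of $C$ lies in $W_0\times W'$. By the first observation, restriction and inclusion give an isomorphism
\begin{equation}\label{eqRestriction}
\widehat H^t(W;Q)\cong\widehat H^t(W_0\times W';Q_0\otimes Q')=\widehat H^t(W_0;Q_0)\otimes I_{P'}.
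\end{equation}
Label the points of $P_0$ by $\Fp\times\{1,2,3\}$. The normalizer of $C$ in $W_0$ is $(C\rtimes\Fp^\times)\times\Sigma_3$. There are exactly $3p$ nonempty $C$-invariant matchings: for $\alpha<\beta$ and $s\in\Fp$, we match $(x,\alpha)$ with $(x+s,\beta)$ for all $x$. For $s\ne0$, such a matching joins the triples into a wheel with $p$ spokes.

By Lemma \ref{lemmaFiltration}, the map $H^{\otimes3p}/\tl{3p}\to\bigoplus_{\alpha<\beta,\,s}H^{\otimes p}$ given by contraction along these matchings is an isomorphism on $\widehat H^*(C;-)$. With $\chi_j:=\widehat H^{2j}(C;R)$, we obtain an exact sequence
$$0\to\widehat H^{2j}(C;\tl{3p})\to\chi_j\otimes\bH^{\otimes3}\to\chi_j\otimes\bigoplus_{\alpha<\beta,\,s}\bH\to\widehat H^{2j+1}(C;\tl{3p})\to0.$$
The $(\alpha,\beta,s)$-component of the middle map is the contraction of the factors $\alpha$ and $\beta$, whatever $s$ is. This can be checked on the elements $(x_1\otimes x_2\otimes x_3)^{\otimes p}$.

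Now twist by the sign and take invariants under $\Fp^\times\times\Sigma_3$, which is exact as $p\ge5$. As before, the first term has no invariants for $|2j|\le p-2$. In the third term, the transposition of $\alpha$ and $\beta$ replaces $s$ by $-s$. It does so with no sign, since the factor $(-1)^p$ from reversing $p$ pairs cancels the sign of the permutation. So the $\Sigma_3$-invariants of the twisted direct sum are the even functions $\Fp\to\bH$. The image of the skew tensors in $\bH^{\otimes3}$ consists of the constant functions.

The even functions $\Fp\to\Fp$, modulo constants, have the basis $s^2,s^4,\dots,s^{p-1}$. So they contain each even character of $\Fp^\times$ exactly once. The invariants of the last term are therefore $\bH$ if $j+(p-1)/2$ is even, and zero otherwise. We have shown that for $|t|\le p-2$,
\begin{equation}\label{eqWheel}
\widehat H^t(W_0;Q_0)\cong\begin{cases}\bH&\text{if }t\equiv p\pmod4,\\0&\text{otherwise.}\end{cases}
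\end{equation}

It remains to pass from Tate cohomology to the functors $L_i$. Let $Q_{hW}$ be the complex that computes $H_*(W;Q)$ from a finite type free resolution over $R[\Sigma_m]$. Let $Z$ be the mapping cone of the norm map $Q_{hW}\to Q^W=I_P$, so that $H_i(Z)=\widehat H^{-i}(W;Q)$ for $i\ge0$. For $i\le p-2$ these modules are reductions modulo $p$ of standard modules, and $H_0(Z)=0$. By (\ref{eqStandard}), the hyperhomology of $Z\otimes V$ is
$$L_i(Z\otimes V)=L_0\big(\widehat H^{-i}(W;Q)\otimes V\big)\qquad\text{for }i\le p-2.$$

The terms of $Q_{hW}\otimes V$ are standard, so $L_i(Q_{hW}\otimes V)=H_i(W;L_0(Q\otimes V))$ for $i\le2p-2$. By Lemma \ref{lemmaFiltration} and Proposition \ref{propDjament}, the module $L_0(Q\otimes\tl n)$ is isomorphic to $R[\Sigma_m]$ if $n=m$, and is zero otherwise. Hence $L_0(Q\otimes V)$ is projective over $R[W]$ for every standard $V$. So in these degrees $L_i(Q_{hW}\otimes V)$ is free for $i=0$ and zero for $i>0$. Since $L_1(Z\otimes V)$ is finite, the long exact sequence gives
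\begin{equation}\label{eqLi}
L_0(I_P\otimes V)\cong L_0(Q\otimes V)_W,\qquad L_i(I_P\otimes V)\cong L_0\big(\widehat H^{-i}(W;Q)\otimes V\big)\quad(0<i\le p-2).
\end{equation}

The first isomorphism shows that $L_0(I_P\otimes V)$ is free, that $\partial_nI_P=0$ for $n\ne m$, and that $\partial_mI_{m,b}$ has the same rank as $\cP_{m,b}$. The map between these two modules is onto, since $\sum_\sigma\sigma([P]\otimes a_1\otimes\dots\otimes a_m)$ pairs with $b_1\otimes\dots\otimes b_m$ to give $[P]$. This proves (2).

The derivation of (\ref{eqLi}) also applies to $(W_0\times W',Q_0\otimes Q')$. Here $L_0(Q_0\otimes Q'\otimes V)$ is projective over $R[W_0]$, and hence over $R[W_0\times W']$. The transfer gives a map between the two norm maps that covers $I_P\subset I_{P_0}\otimes I_{P'}$ and induces (\ref{eqRestriction}) on the cones. So (3) follows from (\ref{eqRestriction}), (\ref{eqWheel}) and (\ref{eqLi}).
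\end{proof}

\section{Proof of Theorem \ref{theorem3}}\label{secProof3}

The theorem splits into two claims, according to the size of $i$. In this section we allow $p=3$, for which the first claim is empty.

\begin{claim}\label{claim1}
Let $1\le i\le p-3$ and $g\gg0$. Then $\kappa_i$ generates a submodule of $H^{2i}(\I_g^1;R)$ isomorphic to $R/B_{i+1}R$, and it is nonzero modulo $p$ exactly when this submodule is nonzero.
\end{claim}

\begin{claim}\label{claim2}
Let $i\ge p-2$ and $g\ge1$. Then $\kappa_i=0$ in $H^{2i}(\I_g^1;\Fp)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim1}]
We saw in Section \ref{secLH} that $H_n(\I)\to H_n(Y)$ is split surjective for $n\le2p-6$. The target is a finitely presented $R$-module, so a section lifts to $H_n(\I_g^1)$ for $g\gg0$. By the universal coefficient theorem, the map $H^{2i}(Y;A)\to H^{2i}(\I_g^1;A)$ is injective for $A=R$ and $A=\Fp$.

We may thus compute in $Y$, using Proposition \ref{propF}. If $i$ is even, then $B_{i+1}=0$ and $\kappa_i$ is the fundamental class of a factor $K(R,2i)$. If $i$ is odd, then $\kappa_i$ generates $\operatorname{Ext}_R(R/B_{i+1}R,R)\cong R/B_{i+1}R$, and its reduction generates $\operatorname{Ext}_R(R/B_{i+1}R,\Fp)$.
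\end{proof}

For the second claim we use Steenrod operations, as was done for the mapping class group in \cite{GMT}.

\begin{proof}[Proof of Claim \ref{claim2}]
Let $\pi:\mathcal C\to B\I_g^1$ be the restriction of the universal bundle, and take $\Fp$-coefficients. The Thom class $U$ of the negative of the vertical tangent bundle satisfies $\mathrm P^1U=-e^{p-1}U$, which gives the Wu formula
$$\mathrm P^1\pi_!(y)=\pi_!(\mathrm P^1y-e^{p-1}y).$$
Over the Torelli group, the components of $\epsilon$ are classes $x_1,\dots,x_{2g}\in H^1(\mathcal C)$, which we number so that $\pi_!(x_1x_2)=1$. By the Leray--Hirsch theorem, $1,x_1,\dots,x_{2g},x_1x_2$ is a basis of $H^*(\mathcal C)$ over $H^*(\I_g^1)$.

Each basis element $y$ is a product of classes of degree one, so $\mathrm P^1y=0$. Also $\pi_!(y)$ has degree at most $0$, so $\mathrm P^1\pi_!(y)=0$. Hence $\pi_!(e^{p-1}y)=0$ for all $y$. The pairing $\pi_!(yy')$ is perfect, by Poincar\'e duality in the fibre. So $e^{p-1}=0$, and $\kappa_i=\pi_!(e^{i+1})$ vanishes for $i\ge p-2$.
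\end{proof}

\begin{remark}
This proof shows that the class $\pi_!(e^{p-1}\epsilon)$, of degree $2p-3$, vanishes modulo $p$ on the Torelli group. So the edge map in Step 1 of the proof of Proposition \ref{propX} is not onto for $b=2p-3$, and a computation in all degrees would have to take Steenrod operations into account.
\end{remark}

\begin{thebibliography}{FFPS03}

\bibitem[BF07]{BF} T. Brendle and B. Farb, \textit{The Birman--Craggs--Johnson homomorphism and abelian cycles in the Torelli group}, Math. Ann. 338 (2007).

\bibitem[Cal15]{Cal} F. Calegari, \textit{The stable homology of congruence subgroups}, Geom. Topol. 19 (2015).

\bibitem[Dja12]{Dja} A. Djament, \textit{Sur l'homologie des groupes unitaires \`a coefficients polynomiaux}, J. K-Theory 10 (2012).

\bibitem[ERW15]{ERW} J. Ebert and O. Randal-Williams, \textit{Torelli spaces of high-dimensional manifolds}, J. Topol. 8 (2015).

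\bibitem[FGV22]{FGV} T. Feng, S. Galatius and A. Venkatesh, \textit{The Galois action on symplectic K-theory}, Invent. Math. 230 (2022).

\bibitem[FFPS03]{FFPS} V. Franjou, E. Friedlander, T. Pirashvili and L. Schwartz, \textit{Rational representations, the Steenrod algebra and functor homology}, Panoramas et Synth\`eses 16, Soc. Math. France, 2003.

\bibitem[FP98]{FP} V. Franjou and T. Pirashvili, \textit{On the Mac Lane cohomology for the ring of integers}, Topology 37 (1998).

\bibitem[Gai26]{Gai} A. Gaifullin, \textit{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem[Gal11]{Gal} S. Galatius, \textit{Stable homology of automorphism groups of free groups}, Ann. of Math. 173 (2011).

\bibitem[GMT06]{GMT} S. Galatius, I. Madsen and U. Tillmann, \textit{Divisibility of the stable Miller--Morita--Mumford classes}, J. Amer. Math. Soc. 19 (2006).

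\bibitem[Joh85]{Joh} D. Johnson, \textit{The structure of the Torelli group III: the abelianization of $\I$}, Topology 24 (1985).

\bibitem[Kaw08]{Kaw} N. Kawazumi, \textit{On the stable cohomology algebra of extended mapping class groups for surfaces}, in: Groups of diffeomorphisms, Adv. Stud. Pure Math. 52 (2008).

\bibitem[KRW20]{KRW} A. Kupers and O. Randal-Williams, \textit{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020), with a corrigendum (2026).

\bibitem[Lin20]{Lin} E. Lindell, \textit{Abelian cycles in the homology of the Torelli group}, arXiv:2010.06910.

\bibitem[MW07]{MW} I. Madsen and M. Weiss, \textit{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[Men65]{Men} J. Mennicke, \textit{Zur Theorie der Siegelschen Modulgruppe}, Math. Ann. 159 (1965).

\bibitem[MP25]{MP} D. Minahan and A. Putman, \textit{The second rational homology of the Torelli group}, preprint, 2025.

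\bibitem[Mum83]{Mum} D. Mumford, \textit{Towards an enumerative geometry of the moduli space of curves}, in: Arithmetic and Geometry II, Birkh\"auser, 1983.

\bibitem[PS17]{PS} A. Putman and S. Sam, \textit{Representation stability and finite linear groups}, Duke Math. J. 166 (2017).

\bibitem[RW22]{RW} O. Randal-Williams, \textit{Stable cohomology of congruence subgroups}, arXiv:2203.01697.

\bibitem[SS15]{SS} S. Sam and A. Snowden, \textit{Stability patterns in representation theory}, Forum Math. Sigma 3 (2015).

\bibitem[Vla26]{Vla} A. Vladimirov, \textit{Torsion in the homology of the Torelli group and the Birman--Craggs--Johnson homomorphism}, arXiv:2607.02107.

\bibitem[Wei13]{Wei} C. Weibel, \textit{The K-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
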